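\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Assumptions}[theorem]{Assumptions}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Betti numbers of level sets in Cartesian powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact connected polyhedron with total Betti number $b$ over a
field. We show that every continuous map $X^N\to\R^q$ has a level set whose
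total Betti number is at least $b^Ne^{-C\log^2N}$, with $C$ independent of $N$
and of the map. This determines the exponential growth rate in Gromov's problem
on the topological size of fibres, for all Cartesian powers and all
codimensions. For tori the rate is $2$, whereas the known lower bound for
$q\ge2$ was $2^{1/(q+1)}$. If $X$ is a closed manifold and the map is generic,
the level can be chosen regular.
\end{abstract}

\maketitle

\section{Introduction and notation}

Let $M$ be a compact polyhedron, for instance a closed smooth manifold, and fix
a coefficient field $\F$. For a compact set $F\subseteq M$ we write $b_j(F)$ for
the (possibly infinite) dimension of its $j$-th \v Cech cohomology, and
$b(F):=\sum_jb_j(F)$. The level sets of a continuous map $f\colon M\to\R^q$ are
denoted by $F_y:=f^{-1}(y)$. The number
\[
w_q(M):=\min_f\ \sup_{y}\ b(F_y)
\]
measures how simple they can be made simultaneously. A constant map shows that
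$w_q(M)\le b(M)$.

By the Morse inequalities, a Morse function on a manifold with large homology has
many critical points. It need not have a complicated level, because the critical
points can be passed one at a time (Example~\ref{ex:surface}). Knauf and
Martynchuk \cite{KM} analysed such a passage by comparing the two neighbouring
levels through the part they have in common. Their exact sequences show that the
homology changes only by a small amount, and the issue is then whether these
small changes can compensate one another. They use this to decide when the
topology of a level changes. We ask how large the topology must
become, and use a weak form of their analysis to pass from critical to regular
levels.

Our subject is the Cartesian power $M=X^N$ of a compact connected polyhedron. We
prove that
\begin{equation}\label{eq:main}
b(X)^N\,e^{-C\log^2N}\ \le\ w_q(X^N)\ \le\ b(X)^N\qquad(N\ge2),
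\end{equation}
where $C$ depends only on $X$, $\F$ and $q$. Thus $w_q(X^N)^{1/N}\to b(X)$ for
every $q$.

In Section~\ref{sec:levels} we record the passage from each level to its
neighbours by an operator on $H^*(M)$. These operators add up to the identity,
and they have small rank if all levels have small cohomology. In
Section~\ref{sec:powers} we show that such a decomposition is impossible for a
Cartesian power; see Theorem~\ref{thm:main}. The main step is a filling
inequality for the rank of operators (Proposition~\ref{prop:fill}).
Section~\ref{sec:appl} treats tori, regular levels of smooth maps, and
individual Betti numbers.

The problem of bounding the topology of fibres from below in terms of the
cohomology of the source is due to Gromov \cite{G1,G2}, with the torus $T^N$ as
its main example; see also the survey \cite{Gu}. He proved that every function
on $T^N$ has a level to which $H^k(T^N)$ restricts with rank at least
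$(1-2k/N)\binom Nk$. This gives the growth rate $2$ for $q=1$. For $q\ge2$, the
best bound known to us is his maximal fibre inequality
\begin{equation}\label{eq:gromov}
w_q(T^N)\ge2^{\lfloor N/(q+1)\rfloor};
\end{equation}
see also \cite{DGPZ}. Alagalingam \cite{Al} obtained the sharp rank $N-q$ in
degree one. He also pointed out that the Betti numbers of the fibres, unlike the
ranks of restriction maps, are not semicontinuous in $f$. All of these estimates
count only classes that come from $M$, and for $q\ge2$ such classes cannot give
\eqref{eq:main}; see Example~\ref{ex:join}. In a different direction, Avramidi
and Delzant \cite{AD} bound the number of cells of fibres for hyperbolic
manifolds.

We borrow two further ideas. The descent through the simplices of the target is
the filling scheme of Almgren and Gromov, as used in \cite{G2,Al}. The final
contradiction comes from the local lemma for subspaces of Ambainis, Kempe and
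Sattath \cite{AKS}. The version we need is proved in the Appendix, together with
a genericity statement.

\section{Level sets and their neighbours}\label{sec:levels}

Large homology alone does not force a large level set.

\begin{example}[Small level sets]\label{ex:surface}
Take the height function on an upright closed orientable surface of genus $g$.
Every nonempty level is a point, a figure eight, or a union of at most two
circles. So $w_1\le4$, although the surface has total Betti number $2g+2$.
\hfill$\Diamond$
\end{example}

This leads to the following question: {\it for which spaces must some level set
be almost as large, in homology, as the space itself?}

We begin with the passage through a critical value. For Morse functions the next
statement is a weak form of the analysis in \cite[Section 2]{KM}.

\begin{proposition}\label{prop:pass}
Let $M$ be a closed manifold, $f\colon M\to\R^q$ a smooth map, and $\ell$ a line
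through $y$ to which $f$ is transverse along $F_y$. Suppose that the critical
points on $F_y$ of the function $g:=f|_{f^{-1}(\ell)}$ have finite Milnor
numbers, with sum $\mu$. Then $f$ has a regular value $y'$ with
$b(F_y)\le b(F_{y'})+\mu$.
\end{proposition}

\begin{proof}
Identify $(\ell,y)$ with $(\R,0)$. Critical points of finite Milnor number are
isolated. So for small $\varepsilon$ the set
$W=g^{-1}[-\varepsilon,\varepsilon]$ is a compact manifold containing no other
critical points, and $y'=-\varepsilon$ is a regular value of $f$. Decreasing
$\varepsilon$ does not change the homotopy type of $W$, hence $b(W)=b(F_y)$ by
continuity of \v Cech cohomology. A small perturbation of $g$ near its critical
points is a Morse function with at most $\mu$ critical points. Thus $W$ arises
from $F_{y'}\times[0,1]$ by attaching at most $\mu$ handles. Now use the exact
sequence of the pair $(W,F_{y'})$.
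\end{proof}

The following picture motivates what comes next. For a Morse function, a level
with small cohomology splits $H^*(M)$, up to an error of small rank, into a part
supported below the level and a part supported above it. As the level rises, the
resulting approximate projection moves from zero to the identity by steps of
small rank, and it almost commutes with cup products. We need a version of this
with $q$ parameters.

\begin{Assumptions}\label{Ass}
From now on $X$ is a compact connected polyhedron, and $H:=H^*(X;\F)$ has top
degree $D\ge1$. (For $D=0$, \eqref{eq:main} is trivial.) We fix $q\ge1$ and a
real number $t>0$. The letter $C$ denotes positive constants that depend only on
$X,\F,q,t$. Finally, $N\ge2$, $V:=H^{\otimes N}=H^*(X^N)$, and
$f\colon X^N\to\R^q$ is continuous. We put
\[
\beta_j:=\sup_y b_j(F_y),\qquad \beta_j^*:=\sum_{i=j-q}^{j+qD}\beta_i .
\]
All tensor products follow the Koszul sign rule.
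\end{Assumptions}

Choose a homogeneous basis $(a_\alpha)$ of $H^{>0}$. Let $\Theta_1$ be the
graded algebra with basis $1,(\theta_\alpha)$, where
\[
\deg\theta_\alpha=1-\deg a_\alpha,\qquad \theta_\alpha\theta_{\alpha'}=0 .
\]
Give $K_1:=\Theta_1\otimes H$ the $\Theta_1$-linear differential
$x\mapsto\sum_\alpha\theta_\alpha\otimes a_\alpha x$. Put
$\Theta:=\Theta_1^{\otimes N}$ and $K:=K_1^{\otimes N}=\Theta\otimes V$. The
\emph{length} of a monomial $m\in\Theta$ is the number of its factors
$\theta_\alpha$. There are at most $CN^q$ monomials of length at most $q$.

A $\Theta$-linear endomorphism of $K$ has the form $\phi=\sum_m m\otimes\phi_m$,
with \emph{coefficients} $\phi_m\in\End V$. These endomorphisms form a complex,
whose differential $\delta$ raises both degree and length by one. It is the
$N$-th tensor power of
\begin{equation}\label{eq:E}
\widetilde E:=\Theta_1\otimes\End H,\qquad
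\delta\phi=\sum_\alpha\theta_\alpha\otimes[a_\alpha,\phi]\quad(\phi\in\End H).
\end{equation}
For oriented simplices $\sigma,\tau$, we write $[\sigma:\tau]$ for the incidence
number.

\begin{proposition}\label{prop:dec}
There are a triangulation $\G$ of a cube in $\R^q$, in which every vertex lies
in at most $\Delta=\Delta(q)$ simplices, and elements
$\Psi_\tau\in\Theta\otimes\End V$ $(\tau\in\G)$ of degree and length $\dim\tau$,
such that

$1)$ $\delta\Psi_\tau=\sum_\sigma[\sigma:\tau]\,\Psi_\sigma$;

$2)$ $\sum_v\Psi_v=\id$, the sum being over the vertices;

$3)$ every coefficient of $\Psi_\tau$ has rank at most $CN^q\beta_j^*$ on $V^j$.
\end{proposition}

\begin{proof}
$\bullet$ \textit{Neighbourhoods of the levels.}
Let $Q$ be a cube containing $f(X^N)$, and put $U(y,r):=f^{-1}(B(y,r))$, with
$B(y,r)$ the open ball. We claim that for every $r>0$ there is $r'\in(0,r/2)$
with
\begin{equation}\label{eq:radius}
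\rk\big[H^j(U(y,r/2))\to H^j(U(y,r'))\big]\le\beta_j
\quad\text{for all }y\in Q\text{ and all }j.
\end{equation}
Indeed, let $z\in Q$ and $\varepsilon<r/4$. The restriction from $U(z,r/4)$ to
$U(z,\varepsilon)$ factors through a compact polyhedron, so it has finite rank.
By continuity of \v Cech cohomology, its rank in each degree $j$ is at most
$\beta_j$ for some $\varepsilon=\varepsilon(z)$. Cover $Q$ by finitely many balls
$B(z,\varepsilon(z)/2)$, and let $r'$ be the smallest of their radii. If $y$ lies
in such a ball, then
\[
U(y,r')\subseteq U(z,\varepsilon(z))\subseteq U(z,r/4)\subseteq U(y,r/2),
\]
which proves \eqref{eq:radius}.

Put $L:=2q+1$, $r_0:=1$ and $r_l:=r_{l-1}'$ for $1\le l\le L$. Let $\G$ be the
standard triangulation of a cubical grid in $Q$, with simplices of diameter less
than $r_L/4$. Triangulate $X$ and give $X^N$ the product cell structure. We take
the triangulation so fine that the image of each closed cell has diameter less
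than $r_L/4$ and lies in the open star of some vertex of $\G$.

For $\tau\in\G$, let $Z^l_\tau$ be the union of the closed cells whose image
lies in $B(v,r_l)$ for every vertex $v$ of $\tau$. Define $Z'_\tau$ in the same
way, with the open star of $v$ in place of the ball. For $v\in\tau$ we have
\[
U(v,r_l/2)\subseteq Z^l_\tau\subseteq U(v,r_l),\qquad Z'_\tau\subseteq Z^L_\tau .
\]
By \eqref{eq:radius}, the restriction $H^j(Z_\tau^{l-1})\to H^j(Z_\tau^l)$ has
rank at most $\beta_j$. The sets $Z'_v$ cover $X^N$, and their nerve is a
subcomplex of $\G$.

$\bullet$ \textit{Twisted cochains.}
Represent each $a_\alpha$ by a simplicial cocycle, denoted by the same letter.
Give $\Theta_1\otimes C^*(X)$ the differential
$d+\sum_\alpha\theta_\alpha\,a_\alpha\cup(\cdot)$. Its $N$-th tensor power is a
complex $\Theta\otimes C^*(X^N)$. For every subcomplex $Z\subseteq X^N$ it has
the quotient complex $\Theta\otimes C^*(Z)$.

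Choose a graded linear map $i\colon H\to C^*(X)$ selecting cocycle
representatives, and primitives of $a_\alpha\cup i(x)-i(a_\alpha x)$ that depend
linearly on $x$. With the appropriate signs, these primitives are the
$\theta_\alpha$-components of a chain map $K_1\to\Theta_1\otimes C^*(X)$
extending $i$. Taking tensor powers, we obtain a $\Theta$-linear chain map
$K\to\Theta\otimes C^*(X^N)$. It is a quasi-isomorphism modulo the $\theta$'s.

Form the \v Cech total complexes
\[
\T^l:=\bigoplus_{\tau\in\G}\Theta\otimes C^*(Z^l_\tau)[-\dim\tau],\qquad
\T':=\bigoplus_{\tau\in\G}\Theta\otimes C^*(Z'_\tau)[-\dim\tau].
\]
Restriction gives $\Theta$-linear chain maps
\begin{equation}\label{eq:chain}
K\xrightarrow{\ 1\otimes\ }C^*(\G)\otimes K\to\T^0\to\dots\to\T^L\to\T' .
\end{equation}
By Mayer--Vietoris, the composite is a quasi-isomorphism modulo the $\theta$'s.
Its cone is a free $\Theta$-module, so a contraction modulo the $\theta$'s lifts
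to a $\Theta$-linear map $s$ with $\partial s+s\partial=\id+{}$nilpotent. Hence
the cone is contractible, and the composite has a $\Theta$-linear homotopy
inverse $\rho\colon\T'\to K$.

$\bullet$ \textit{Small rank.}
On each $C^*(Z^l_\tau)$ choose an operator $s$ of degree $-1$ such that
$\id-ds-sd$ is a projection onto a space of cocycles representing the
cohomology. Extend these operators $\Theta$-linearly to $\T^l$, and put
$e_l:=\id-\partial s-s\partial$, where $\partial$ is the total differential. The
chain map
\[
R_l:=e_l\circ(\text{restriction})\circ e_{l-1}\colon\T^{l-1}\to\T^l
\]
is homotopic to the restriction. It maps the summand of $\tau$ into the summands
of simplices $\sigma\supseteq\tau$.

Write $R_l=R_l^0+R_l^+$, where $R_l^0$ preserves the sum of $\dim\tau$ and the
length, and $R_l^+$ raises it. On the summand of $\tau$, the map $R_l^0$ is the
$\Theta$-linear extension of a map of cochains that has rank at most $\beta_i$
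in degree $i$.

Replace the arrows $\T^{l-1}\to\T^l$ in \eqref{eq:chain} by $R_l$ and compose
with $\rho$. This gives a chain map $\Psi\colon C^*(\G)\otimes K\to K$ whose
restriction to $1\otimes K$ is homotopic to the identity. Its components
$\Psi_\tau$ have degree $\dim\tau$ and satisfy 1). They satisfy 2) modulo the
$\theta$'s, since there the differential of $K$ vanishes. Keep only the part of
$\Psi_\tau$ of length $\dim\tau$. Then 1) still holds, and 2) holds exactly.

To prove 3), work modulo monomials of length greater than $q$. Then
$R_L^+\cdots R_1^+=0$, because $L>2q$. Therefore
\[
R_L\cdots R_1=\sum_{l=1}^L R_L\cdots R_{l+1}\,R_l^0\,R_{l-1}^+\cdots R_1^+ .
\]
Apply this to the image of $V^j$ placed at $\tau$. The factor $R_l^0$ is then
evaluated on at most $\Delta$ simplices $\sigma\supseteq\tau$ and at most $CN^q$
monomials $m$, in the cochain degrees
\[
j+\dim\tau-\dim\sigma-\deg m\ \in\ [\,j-q,\ j+qD\,].
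\]
This proves 3).
\end{proof}

\section{Level sets in Cartesian powers}\label{sec:powers}

\subsection{The size of an operator}\label{sub:size}
For a finite-dimensional graded space $U\ne0$ and $\phi\in\End U$, put
\[
\dim_tU:=\sum_jt^j\dim U^j,\qquad
|\phi|:=\frac1{\dim_tU}\sum_jt^j\rk\big(\phi|_{U^j}\big).
\]
For $t=1$ and homogeneous $\phi$, this is the normalized rank. The size
$|\cdot|$ is subadditive, and $|\phi\otimes\id|=|\phi|$. If $A\colon U\to U'$ is
linear and $B\colon U'\to U$ is homogeneous of degree $e$, then
\begin{equation}\label{eq:sandwich}
|A\phi B|\le t^{-e}\,\frac{\dim_tU}{\dim_tU'}\,|\phi| .
\end{equation}
On a space of the form $\Theta_1^{\otimes n}\otimes\End U$ we use
$\|\sum_m m\otimes\phi_m\|:=\sum_m|\phi_m|$.

Let $T$ be a homogeneous linear map between graded subspaces of such spaces. We
say that $T$ has \emph{cost} at most $c$ if
\[
\|(T\otimes\id)\phi\|\le c\,\|\phi\|
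\]
whenever $\id$ is the identity of a further space of this form. The cost is
subadditive, and it is submultiplicative under composition and tensor products.
Reordering tensor factors has cost one. So have the Koszul signs, which amount
to composing coefficients with operators $(-1)^{\deg}$. Any fixed $T$ has finite
cost: it is a finite sum of maps $m\otimes\phi\mapsto m'\otimes A\phi B$ with
homogeneous $A$ and $B$, and \eqref{eq:sandwich} applies to $A\otimes\id$ and
$B\otimes\id$.

\subsection{A filling inequality}
Define the \emph{weight} on $\widetilde E^{\otimes n}$ as degree minus length.
It is preserved by $\delta$. Let
\[
E:=\End H\oplus\delta(\End H)\subseteq\widetilde E .
\]
This complex has no cohomology in length one. By \eqref{eq:E}, a cocycle $\phi$
of length zero commutes, in the graded sense, with multiplication by $H$. It is
therefore determined by $\phi(1)$. Since $X$ is connected, we conclude:
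\begin{equation}\label{eq:coh}
\text{$E$ is acyclic in negative weights, and has cohomology $\F\cdot\id$ in
weight $0$.}
\end{equation}

Let $E_n^-$ and $E_n^0$ be the subcomplexes of $E^{\otimes n}$ of negative and
of zero weight. For any set of weights, the projection of $E^{\otimes n}$ onto
these weights has cost at most $nD+1$. Indeed, on each coefficient it has the
form $\phi\mapsto\sum_{d=0}^{nD}P'_d\,\phi\,P_d$, where $P_d$ projects
$H^{\otimes n}$ onto degree $d$ and $P'_d$ projects it onto a set of degrees.

Let $\End_0$ denote degree-preserving endomorphisms. The part of $E_n^0$ of
length zero is $\End_0H^{\otimes n}$. We introduce an auxiliary copy of
$H^{\otimes n}$, on which $\delta$ does not act, and two chain maps
\[
\iota_n,\ \pi_n\colon E_n^0\to E_n^0\otimes\End_0H^{\otimes n}.
\]
The first is $\iota_n\phi:=\phi\otimes\id$. The second vanishes in positive
length and is $\pi_n\phi:=\id\otimes\phi$ in length zero. Both have cost at most
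one. The auxiliary copy will play the role that a random cone point plays in the
combinatorial filling inequalities of \cite{G2}.

\begin{proposition}\label{prop:fill}
There are linear maps
\[
\kappa_n\colon E_n^-\to E_n^-,\qquad
h_n\colon E_n^0\to E_n^0\otimes\End_0H^{\otimes n},
\]
which preserve the weight, lower the length by one, have cost at most
$e^{C\log^2(2n)}$, and satisfy
\[
\delta\kappa_n+\kappa_n\delta=\id,\qquad \delta h_n+h_n\delta=\iota_n-\pi_n .
\]
\end{proposition}

\begin{proof}
For $n=1$ the maps exist by \eqref{eq:coh}, because $\iota_1$ and $\pi_1$ agree
on $\id$. Their cost is a constant.

For $n\ge2$, write $n=n_1+n_2$ with $n_1=\lceil n/2\rceil$. Let $c$ bound the
costs of the maps already constructed for $n_1$ and $n_2$. Denote by $u_1,u_2$
the weights in the two factors of
$E^{\otimes n}=E^{\otimes n_1}\otimes E^{\otimes n_2}$. Each of them is
preserved by $\delta$.

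If $u_1+u_2<0$, then either $u_1<0$, or $u_1\ge0$ and $u_2<0$. On these two
direct summands of $E_n^-$, put
\[
\kappa_n:=\kappa_{n_1}\otimes\id\qquad\text{and}\qquad
\kappa_n:=\id\otimes\kappa_{n_2},
\]
respectively. Including the two projections, the cost is at most $2(nD+1)c$.

The complex $E_n^0$ is the direct sum of three subcomplexes, given by $u_1<0$,
$u_1>0$ and $u_1=0$. The first two are contracted by
$\kappa=\kappa_{n_1}\otimes\id$ and $\kappa=\id\otimes\kappa_{n_2}$,
respectively. On them we put $h_n:=(\iota_n-\pi_n)\kappa$. The third is
$E_{n_1}^0\otimes E_{n_2}^0$, where $\iota_n=\iota_{n_1}\otimes\iota_{n_2}$ and
$\pi_n=\pi_{n_1}\otimes\pi_{n_2}$. There we put
\[
h_n:=h_{n_1}\otimes\iota_{n_2}+\pi_{n_1}\otimes h_{n_2}.
\]
In all three cases $\delta h_n+h_n\delta=\iota_n-\pi_n$. Each of the three
formulas has cost at most $2c$, so $h_n$ has cost at most $6(nD+1)c$.

The recursion has $\lceil\log_2n\rceil$ levels. Hence the costs are at most
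$C\,(6(nD+1))^{\lceil\log_2n\rceil}$.
\end{proof}

\subsection{The lower bound}
Let $P(t):=\dim_tH$ be the Poincar\'e polynomial of $X$.

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{Ass},
\[
\sum_jt^j\min\big\{b_j(X^N),\,\beta_j^*\big\}\ \ge\ e^{-C\log^2N}\,P(t)^N .
\]
\end{theorem}

\begin{proof}
Let $\eta$ be the left-hand side divided by $P(t)^N=\dim_tV$. The elements
$\Psi_\tau$ of Proposition~\ref{prop:dec} have weight zero, and 3) gives
$\|\Psi_\tau\|\le CN^{2q}\eta$.

Choose a retraction $\widetilde E\to E$ that preserves weight and length. It is
a chain map, and it is the identity in length zero. Apply its $N$-th tensor
power to all $\Psi_\tau$. On each term of $\Psi_\tau$ it acts nontrivially in at
most $q$ factors, so the norms grow at most by a factor $C$. We may thus assume
that $\Psi_\tau\in E_N^0$, with 1) and 2) still valid.

Take a separate copy $V_\sigma$ of $V$ for every simplex $\sigma\in\G$ of
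positive dimension, and put $\mathcal H:=\bigotimes_\sigma V_\sigma$. Let
$h_\sigma$ be the map $h_N$ with $V_\sigma$ as the auxiliary copy. By descending
induction on $\dim\tau$, define
\begin{equation}\label{eq:descent}
\Phi_\tau:=\Psi_\tau-\sum_\sigma[\sigma:\tau]\,h_\sigma\Phi_\sigma
\ \in\ E_N^0\otimes\bigotimes_{\sigma\supsetneq\tau}\End_0V_\sigma .
\end{equation}
Here all operators are extended by the identity on the factors they do not
involve. The expression $h_\sigma\Phi_\sigma$ makes sense because $\Phi_\sigma$
does not involve $V_\sigma$. The element $\Phi_\tau$ has length $\dim\tau$.

We claim that $\delta\Phi_\tau=0$. For $\dim\tau=q$ this is 1). Suppose it holds
for the simplices $\sigma$ in \eqref{eq:descent}. These $\Phi_\sigma$ have
positive length, so Proposition~\ref{prop:fill} gives
$\delta h_\sigma\Phi_\sigma=\Phi_\sigma$. Hence
\[
\delta\Phi_\tau=\sum_\sigma[\sigma:\tau](\Psi_\sigma-\Phi_\sigma)
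=\sum_{\sigma,\sigma'}[\sigma':\sigma][\sigma:\tau]\,h_{\sigma'}\Phi_{\sigma'}=0 .
\]

By \eqref{eq:coh} and the K\"unneth formula, the only cocycles of length zero in
$E_N^0$ are the multiples of the identity. So for each vertex $v$ we have
$\Phi_v=\id\otimes\lambda_v$, where $\lambda_v\in\End_0\mathcal H$ involves only
the factors $V_\sigma$ with $v\in\sigma$. The two ends of an edge have opposite
incidence numbers. Therefore 2) yields
\begin{equation}\label{eq:sum}
\sum_v\lambda_v=\id .
\end{equation}
The recursion \eqref{eq:descent} has $q$ steps, each with at most $\Delta$
summands. So, by Proposition~\ref{prop:fill},
\[
|\lambda_v|=\|\Phi_v\|\le e^{C\log^2N}\eta .
\]

Two operators $\lambda_v$ and $\lambda_{v'}$ with $v\ne v'$ involve a common
factor only if $v$ and $v'$ are adjacent. If $e^{C\log^2N}\eta\le1/(4\Delta)$,
then Lemma~\ref{lem:local} in the Appendix provides a nonzero vector annihilated
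by all $\lambda_v$. This contradicts \eqref{eq:sum}, and the theorem follows.
\end{proof}

\begin{corollary}\label{cor:total}
Every continuous map $X^N\to\R^q$ has a level set with
\[
b(F_y)\ge b(X)^Ne^{-C\log^2N}.
\]
In particular, \eqref{eq:main} holds.
\end{corollary}

\begin{proof}
Take $t=1$. The sum in Theorem~\ref{thm:main} has at most $ND+1$ nonzero terms,
and each $\beta_j^*$ is a sum of at most $C$ numbers $\beta_i$. So a single
$\beta_i$ already satisfies the bound, with a larger $C$.
\end{proof}

\begin{remark}
\mbox{ }
\begin{enumerate}
\item The target may be any metrizable space of covering dimension at most $q$.
Indeed, the image is compact and embeds in $\R^{2q+1}$ by the Menger--N\"obeling
theorem, and composing with the embedding does not change the nonempty levels.
\item Connectedness is needed. If $X$ consists of two points, then $X^N$ embeds
in $\R$.
\item We do not know whether the factor $e^{-C\log^2N}$ can be replaced by a
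constant. For functions on the torus ($q=1$), Gromov's estimate loses only a
power of $N$, and is better than ours.
\end{enumerate}
\end{remark}

\section{Applications}\label{sec:appl}

\subsection{Tori}
For $X=S^1$ and any field, Corollary~\ref{cor:total} improves \eqref{eq:gromov}
to
\[
2^{\,N-C\log^2N}\le w_q(T^N)\le2^N .
\]
For $q\ge2$, the cohomology found in this way need not come from the torus. To
see this we use a standard construction; compare \cite{BB}.

\begin{example}\label{ex:join}
Colour the vertices of the barycentric subdivision of a triangulated $T^N$ by
the dimensions $0,\dots,N$. Divide the colours into $q+1$ groups of nearly equal
size. Sending each group to one vertex of the $q$-simplex defines a simplicial
map to $\R^q$.

Each level lies in an open set on which one barycentric coordinate is positive.
This set deformation retracts to the subcomplex spanned by the corresponding
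group, which has dimension at most $N/(q+1)$. Hence $H^*(T^N)$ restricts to
every level with rank at most $\sum_{k\le N/(q+1)}\binom Nk$. For $q\ge2$ this
is less than $1.89^N$. Nevertheless, one of these levels has total Betti number
at least $2^{N-C\log^2N}$.
\hfill$\Diamond$
\end{example}

\subsection{Regular levels of smooth maps}
A critical level of a generic map is only slightly larger than one of its
regular neighbours. So the lower bound is attained on a smooth submanifold.

\begin{theorem}\label{thm:smooth}
Let $X$ be a closed connected manifold and $N\dim X\ge2q$. Every map in a
residual subset of $C^\infty(X^N,\R^q)$ has a regular value $y$ with
\[
b(F_y)\ge b(X)^Ne^{-C\log^2N}-\mu(q),
\]
where $\mu(q)$ depends only on $q$. For $q=1$ this holds, with $\mu(1)=1$, for
every Morse function with distinct critical values.
\end{theorem}

\begin{proof}
Combine Corollary~\ref{cor:total}, Proposition~\ref{prop:pass} and
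Lemma~\ref{lem:generic}.
\end{proof}

\subsection{Individual Betti numbers}
The parameter $t$ allows us to locate the large Betti numbers.

\begin{corollary}
Let $0<\alpha<D$, and choose $t>0$ with $tP'(t)/P(t)=\alpha$. For every
continuous map $X^N\to\R^q$ there are a value $y$ and a degree $i$ with
$|i-\alpha N|\le C\sqrt N\log N$ such that
\[
b_i(F_y)\ \ge\ e^{-C\log^2N}\,t^{-i}P(t)^N\ \ge\ e^{-C\log^2N}\,b_i(X^N).
\]
\end{corollary}

\begin{proof}
The numbers $t^jb_j(X^N)/P(t)^N$ form the law of a sum of $N$ independent
variables with values in $[0,D]$ and mean $\alpha$. By Hoeffding's inequality,
the degrees with $|j-\alpha N|>A\sqrt N\log N$ carry mass at most
$2e^{-2A^2\log^2N/D^2}$. For a large constant $A$, this is less than half of the
factor $e^{-C\log^2N}$ in Theorem~\ref{thm:main}. Hence one of the remaining
degrees $j$ satisfies $t^j\beta_j^*\ge e^{-C\log^2N}P(t)^N$, with a larger $C$.
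Choose the largest term $\beta_i$ of $\beta_j^*$, and note that $|i-j|\le qD$.
\end{proof}

\section{Appendix}

We prove the two auxiliary statements used above. The first is the local lemma
of \cite{AKS}, adapted to graded spaces over an arbitrary field. We include the
short proof.

\begin{lemma}\label{lem:local}
Let $\mathcal H$ be a finite tensor product of nonzero finite-dimensional graded
spaces, and let $\Delta\ge1$. Let $(\lambda_v)$ be a finite family of
degree-preserving operators, each acting on some of the factors. Suppose that
each $\lambda_v$ shares factors with at most $\Delta$ of the others, and that
$|\lambda_v|\le p:=1/(4\Delta)$. Then $\bigcap_v\ker\lambda_v\ne0$.
\end{lemma}

\begin{proof}
For a set $S$ of indices, put $W_S:=\bigcap_{v\in S}\ker\lambda_v$. This is a
graded subspace. Write $\nu(S):=\dim_tW_S$. We show by induction on $|S|$ that
\begin{equation}\label{eq:lll}
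\nu(S)-\nu(S\cup\{v\})\le2p\,\nu(S)\qquad(v\notin S).
\end{equation}
Let $S'\subseteq S$ consist of the indices that share no factor with $v$. The
quotient $W_S/W_{S\cup\{v\}}$ embeds in $W_{S'}/W_{S'\cup\{v\}}$. The operator
$\lambda_v$ and those indexed by $S'$ act on disjoint sets of factors. Hence
\[
\nu(S)-\nu(S\cup\{v\})\le\nu(S')-\nu(S'\cup\{v\})=|\lambda_v|\,\nu(S')
\le p\,\nu(S').
\]
Adding the elements of $S\setminus S'$ one at a time, the induction hypothesis
gives
\[
\nu(S)\ge(1-2p)^\Delta\,\nu(S')\ge\tfrac12\,\nu(S').
\]
This proves \eqref{eq:lll}. Since $2p<1$, it follows that $\nu(S)>0$ for every
$S$.
\end{proof}

The second statement collects standard facts from singularity theory.

\begin{lemma}\label{lem:generic}
For every $q$ there is a number $\mu(q)$ with the following property. If $M$ is
a closed manifold of dimension $m\ge2q$, then the maps in a residual subset of
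$C^\infty(M,\R^q)$ satisfy the hypothesis of Proposition~\ref{prop:pass} at
every $y$, with $\mu\le\mu(q)$.
\end{lemma}

\begin{proof}
We use the multijet transversality theorem \cite{GG}. Differentials of corank at
least two have codimension $2(m-q+2)>m$, so they do not occur. The presence of
$s$ critical points on one level is a condition of codimension
$s(m-q+1)+(s-1)q$ on the $sm$-dimensional space of $s$-tuples. Hence $s\le q$.
In particular, every $y$ lies on a line $\ell$ to which $f$ is transverse along
$F_y$.

Near a critical point, the level is the hypersurface $\{g=0\}$ in the manifold
$f^{-1}(\ell)$. The Milnor number of $g$ is an invariant of its contact class
\cite{GLS}, so it does not depend on $\ell$. The critical set of $f$ has
dimension $q-1$. By transversality, the germs $g$ therefore avoid any given
contact-invariant algebraic set of codimension at least $q$ in the space of jets
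of functions with a critical point.

Hessians of corank $c$ have codimension $c(c+1)/2$, so $c<q$. By the splitting
lemma, $g$ has the same Milnor number as a germ in $c$ variables with zero
$2$-jet, and the jet of this germ depends submersively on that of $g$. For fixed
$c$, the codimension of the set of germs with Milnor number greater than $k$
tends to infinity with $k$; this is Tougeron's theorem \cite{To}. So all the
Milnor numbers are bounded by a number $k(q)$ independent of $m$, and we can
take $\mu(q)=q\,k(q)$.
\end{proof}

\end{document}
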